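\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\scal}{\mathrm{Scal}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\hess}{Hess}
\DeclareMathOperator{\ric}{Ric}
\let\<\langle
\let\>\rangle

\begin{document}

\title[The sharp Hoffman--Spruck inequality]
{The sharp Hoffman--Spruck inequality in hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the best constant in the Sobolev inequality of Hoffman and
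Spruck for submanifolds of codimension one or two in hyperbolic space
$\bH^n$, and for surfaces in an arbitrary three-dimensional
Cartan--Hadamard manifold. It is the Euclidean isoperimetric constant.
In particular, all compact minimal hypersurfaces of $\bH^n$ satisfy the
Euclidean isoperimetric inequality, with no assumption on their topology
or stability. We also prove the sharp logarithmic Sobolev inequality in
every codimension, and a refinement of the Sobolev inequality which
records the negative curvature of $\bH^n$. As an application we obtain a
Penrose type inequality for asymptotically hyperbolic graphs with mean
convex inner boundary, whose constants tend to those of the anti-de
Sitter Schwarzschild metric as $n\to\infty$.
\end{abstract}

\maketitle

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

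In 1974, Hoffman and Spruck \cite{HS} extended the Sobolev inequality of
Allard \cite{Allard} and Michael--Simon \cite{MS} to submanifolds of
curved spaces. For a compact $k$-dimensional submanifold $\Sigma$ of a
Cartan--Hadamard manifold, with mean curvature vector $H$, and for a
function $f\geq0$, their result reads
\begin{equation}\label{eqHS}
\int_\Sigma\big(|\nabla f|+f|H|\big)\,d\mu+\int_{\partial\Sigma}f\,d\mu
\geq c_k\Big(\int_\Sigma f^{\frac{k}{k-1}}\,d\mu\Big)^{\frac{k-1}{k}}.
\end{equation}
Their constant $c_k$ is exponentially small in $k$. Small discs show that
no constant can exceed the Euclidean isoperimetric constant
$k|B^k|^{1/k}$, and it is natural to ask whether this value is
admissible.

For Euclidean space the question was answered by Brendle \cite{BrIso} in
codimension one and two, using the Alexandrov--Bakelman--Pucci method in
the spirit of Trudinger \cite{Tr} and Cabr\'e \cite{Cabre}. He also
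proved a sharp logarithmic Sobolev inequality \cite{BrLog}, and treated
ambient spaces of non-negative curvature \cite{BrCurv}. The last proof
needs the exponential map to contract volume, which fails in negative
curvature. There the sharp results known to us concern special classes of
submanifolds. Choe and Gulliver \cite{CG} treated two-dimensional minimal
surfaces in $\bH^n$ with radially connected boundary. Filling
inequalities, such as that of Schulze \cite{Schulze}, apply to area
minimizers but not to other minimal submanifolds. To our knowledge the
best constant in \eqref{eqHS} has not been determined for hypersurfaces
of $\bH^n$.

This constant appears in general relativity. Dahl, Gicquaud and Sakovich
\cite{DGS} bounded the mass of an asymptotically hyperbolic graph from
below by a weighted integral of the mean curvature of its inner boundary
$\partial\Omega\subset\bH^n$. For mean convex $\partial\Omega$ they
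applied \eqref{eqHS}, and obtained a Penrose type inequality which loses
a factor of order $2^nn$. Under further hypotheses the conjectured
Penrose inequality is now known. For graphs it was proved by de Lima and
Gir\~ao \cite{LG} when $\partial\Omega$ is star-shaped and strictly mean
convex, building on \cite{BHW}, and by Harvie \cite{Harvie} when $\Omega$
is outer-minimizing and $n\leq7$. General three-dimensional initial data
are treated in the preprint \cite{OAI}, in terms of the least enclosing
area.

Here we prove that \eqref{eqHS} holds with $c_k=k|B^k|^{1/k}$ for all
submanifolds of codimension one or two in $\bH^n$, and for all surfaces
in Cartan--Hadamard $3$-manifolds. The precise statements are collected
in Theorem~\ref{THM-Main}.

The Euclidean proof counts how often a gradient map covers the unit ball.
In a curved space gradients at different points cannot be compared, and
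we give two substitutes for this count. The first is an integral
inequality for convex functions on the ambient space, which we apply to
the convex envelope of a function on $\Sigma$. This is a functional
counterpart of the convex hull arguments of Kleiner \cite{Kleiner} and
Ghomi--Spruck \cite{GS}. The second uses Busemann functions as barriers,
together with the Sobolev inequality on the sphere at infinity. It
produces an additional positive term.

The paper is arranged as follows. Section~\ref{secPrel} contains notation
and the main theorem. The inequality for convex functions is derived in
Section~\ref{secConvex}. In Section~\ref{secHS} we transfer it to
submanifolds (Proposition~\ref{propCover}) and prove the first two parts
of Theorem~\ref{THM-Main}. The third part is proved in
Section~\ref{secInfty}, with the help of a matrix inequality from
Appendix~\ref{appMatrix}. In Section~\ref{secPenrose} we return to the
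mass of graphs and point out what remains open.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{secPrel}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Submanifolds and the main theorem}

A Cartan--Hadamard manifold is a complete simply connected Riemannian
manifold of non-positive sectional curvature. Throughout the paper
\[
(N^n,b)\ \text{is either $\bH^n$, $n\geq3$, or a Cartan--Hadamard
manifold with $n=3$.}
\]
We fix an origin in $N$ and let $r$ be the distance from it. The volume
of the unit ball in $\bR^k$ is $|B^k|$, and that of the unit sphere $S^k$
is $\omega_k$. Recall that
\begin{equation}\label{eqArch}
\omega_{k+1}=(k+2)|B^{k+2}|=2\pi|B^k|.
\end{equation}

Let $\Sigma$ be a compact manifold of dimension $k$, $2\leq k<n$,
possibly with boundary, which is smoothly immersed in $N$. We write
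$l=n-k$ for the codimension, $S(v,w)=(\nabla_vw)^\perp$ for the second
fundamental form, $H=\tr S$ for the mean curvature vector, and $\eta$ for
the outward conormal of $\partial\Sigma$. For a smooth function $f\geq0$
on $\Sigma$ set
\[
\cE(f)=\int_\Sigma\sqrt{|\nabla f|^2+f^2|H|^2}\,d\mu
+\int_{\partial\Sigma}f\,d\mu .
\]
This is at most the left-hand side of \eqref{eqHS}. The norm of
$L^q(\Sigma)$ is denoted by $\|\cdot\|_q$.

\begin{theorem}\label{THM-Main}
Let $\Sigma$ and $N$ be as above and let $f\geq0$ be smooth on $\Sigma$.
\begin{itemize}
\item If $l\in\{1,2\}$, then
\begin{equation}\label{eqSharp}
\cE(f)\geq k|B^k|^{\frac1k}\,\|f\|_{\frac{k}{k-1}} .
\end{equation}
For $l\geq3$ the same holds with $|B^k|$ replaced by $n|B^n|/(l|B^l|)$.
\item If $\partial\Sigma=\emptyset$, $f>0$ and $\int_\Sigma f\,d\mu=1$,
then in every codimension
\begin{equation}\label{eqLog}
\int_\Sigma f\log f\,d\mu+k+\frac k2\log(4\pi)
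\leq\int_\Sigma\Big(\frac{|\nabla f|^2}{f}+f|H|^2\Big)\,d\mu .
\end{equation}
\item If $N=\bH^n$, $l\in\{1,2\}$ and $k\geq3$, then
\begin{equation}\label{eqRefined}
\cE(f)^2\geq k^2|B^k|^{\frac2k}\,\|f\|_{\frac{k}{k-1}}^2
+\beta_k^2\,\|f\|_1^2,
\qquad\beta_k=\frac{(k-1)(k-3)}{k+1}.
\end{equation}
\end{itemize}
\end{theorem}

The constants in the first two parts are the ones found by Brendle in
Euclidean space. Testing with $f=1$ on small discs, and with concentrated
Gaussians, shows that the constant $k|B^k|^{1/k}$ and the constant in
\eqref{eqLog} are optimal. Large balls in $\bH^k$ show that
$\beta_k=k-5+\frac8{k+1}$ cannot be replaced by any number larger than
$k-1$. Taking $f=1$ and $H=0$ gives the following.

\begin{corollary}\label{corMin}
Let $\Sigma^k$ be a compact minimal submanifold of codimension one or two
in $\bH^n$, or a compact minimal surface in a Cartan--Hadamard
$3$-manifold. Then
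$|\partial\Sigma|\geq k|B^k|^{1/k}|\Sigma|^{(k-1)/k}$.
\end{corollary}

\subsection{A Neumann problem}

Let $u\in C^2(\Sigma)$. For $x\in\Sigma$ and $y\in T_x^\perp\Sigma$ put
\[
\xi(x,y)=\nabla u(x)+y\in T_xN,\qquad
Q(x,y)=\hess^\Sigma u(x)-\<S(x),y\>.
\]
We identify symmetric $2$-tensors with endomorphisms. The tensor $Q$
arises in two ways. Along a curve $(x(t),y(t))$ in the normal bundle, the
tangential part of the covariant derivative of $\xi$ is
\begin{equation}\label{eqDxi}
(\nabla_t\,\xi)^T=Q\,\dot x .
\end{equation}
Also, if $\psi$ is a smooth function on $N$ with
$\nabla\psi(x)=\xi(x,y)$, then at $x$
\begin{equation}\label{eqHessRestr}
\hess^\Sigma(u-\psi)=Q-(\hess^N\psi)|_{T_x\Sigma}.
\end{equation}

We choose $u$ as in \cite{BrIso}.

\begin{lemma}\label{lmNeumann}
Let $\Sigma$ be connected, and let $f,h$ be smooth positive functions
with $\int_\Sigma fh\,d\mu=\cE(f)$. Then there is $u\in C^2(\Sigma)$ such
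that $du(\eta)=1$ on $\partial\Sigma$, and $\tr Q(x,y)\leq h(x)$ whenever
$|\xi(x,y)|\leq1$.
\end{lemma}

\begin{proof}
The hypothesis is the solvability condition for the problem
\[
\divg(f\nabla u)=fh-\sqrt{|\nabla f|^2+f^2|H|^2},\qquad du(\eta)=1 .
\]
The right-hand side is Lipschitz, so $u\in C^{2,\alpha}(\Sigma)$. If
$|\xi|\leq1$, then
\[
f\tr Q=f\Delta u-f\<H,y\>
=fh-|\nabla f+fH|-\<\nabla f+fH,\xi\>\leq fh.\qedhere
\]
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Total curvature of convex functions}\label{secConvex}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Computation of divergences}

Let $\psi$ be a smooth function on $N$, and set $X=\nabla\psi$ and
$A=\hess\psi$. Let $\sigma_j$ be the elementary symmetric functions of
the eigenvalues of $A$. The Newton tensors are $T_0=I$ and
$T_j=\sigma_jI-T_{j-1}A$. They satisfy
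\[
\tr T_j=(n-j)\sigma_j,\qquad\tr(T_{j-1}A)=j\sigma_j,\qquad
T_{n-1}A=(\det A)I,
\]
and $0\leq T_j\leq\sigma_jI$ when $A\geq0$. For $n=3$ we also use the
divergence free tensor $G=\frac12\scal\,b-\ric$. If $v$ is a unit vector,
$G(v,v)$ is the sectional curvature of $v^\perp$, so $G\leq0$.

\begin{lemma}\label{lmDiv}
We have $\divg T_1=-\ric(X)$. If $N=\bH^n$, then
\begin{equation}\label{eqDivHyp}
\divg T_j=(n-j)\,T_{j-1}X\qquad(1\leq j\leq n-1).
\end{equation}
If $n=3$, then
\begin{equation}\label{eqDiv3}
\<\divg T_2,X\>=G(AX,X)-|X|^2\<G,A\>.
\end{equation}
\end{lemma}

\begin{proof}
Let $(e_i)$ be an orthonormal basis. From
$d\sigma_j(Y)=\tr(T_{j-1}\nabla_YA)$ and
$(\nabla_YA)e_i-(\nabla_{e_i}A)Y=R(Y,e_i)X$ we obtain
\begin{equation}\label{eqRec}
\<\divg T_j,Y\>=-\<\divg T_{j-1},AY\>+\sum_i\<R(Y,e_i)X,T_{j-1}e_i\>.
\end{equation}
The case $j=1$ is the first claim. In $\bH^n$ the sum in \eqref{eqRec}
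equals
\[
(n-j+1)\sigma_{j-1}\<X,Y\>-\<T_{j-1}X,Y\>,
\]
and \eqref{eqDivHyp} follows by induction.

Let $n=3$, $j=2$ and $Y=X$. Both the right-hand side of \eqref{eqRec} and
that of \eqref{eqDiv3} are quadratic in $X$, so we may take $X=e_3$. As
$\ric=(\tr G)b-G$, the first term in \eqref{eqRec} is
\[
\ric(X,AX)=(G_{11}+G_{22})A_{33}-G_{13}A_{13}-G_{23}A_{23}.
\]
As $\<R(X,v)X,w\>=-G(X\times v,X\times w)$, the second term is
\[
-(A_{22}+A_{33})G_{22}-(A_{11}+A_{33})G_{11}-2A_{12}G_{12}.
\]
These add up to $G(Ae_3,e_3)-\<G,A\>$.
\end{proof}

\subsection{An integral inequality}

We shall work with convex functions of class $C^{1,1}_{\rm loc}$ on $N$.
On any closed ball such a function is the $C^1$ limit of smooth functions
with positive definite Hessians, and these Hessians can be taken to be
uniformly bounded and to converge almost everywhere. To see this, mollify
in global normal coordinates. The Hessian of the mollified function
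differs from the mollified Hessian by a term which tends to zero
uniformly, so it suffices to add a small multiple of $r^2$.

\begin{proposition}\label{propConvex}
Let $\psi\in C^{1,1}_{\rm loc}(N)$ be convex, let $D=\{r\leq R\}$, and
suppose that $\partial_r\psi>s_1>0$ on $\partial D$. Then for every
continuous $\rho\geq0$ with compact support in $(0,s_1)$,
\begin{equation}\label{eqConvex}
\int_D\rho(|\nabla\psi|)\det\hess\psi\,d\mu^b
\geq\int_{\bR^n}\rho(|\zeta|)\,d\zeta .
\end{equation}
\end{proposition}

\begin{proof}
By approximation we may assume that $\psi$ is smooth and that $A>0$ on
$D$. Then $\psi$ has exactly one critical point $z_0$ in $D$. Away from
$z_0$ we consider the vector field
\[
Z=|X|^{-n}\,T_{n-1}X ,
\]
which also underlies the comparison formula of \cite{GS}. Since
$T_{n-1}A=(\det A)I$,
\[
\divg Z=|X|^{-n}\<\divg T_{n-1},X\>,\qquad
\<Z,\nabla|X|\>=|X|^{1-n}\det A .
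\]
In normal coordinates at $z_0$ we have
$Z=(\det A_0)\,|A_0z|^{-n}z+O(|z|^{2-n})$, where $A_0=A(z_0)$. Hence the
flux of $Z$ through small spheres around $z_0$ tends to $\omega_{n-1}$.

For $0<s<s_1$ the set $D_s=\{z\in D:|X|\leq s\}$ does not meet
$\partial D$. Its boundary is smooth, because $\nabla|X|=AX/|X|\neq0$.
Let $F(s)$ be the outward flux of $Z$ through $\partial D_s$. We claim
that $F(s)\geq\omega_{n-1}$.

If $N=\bH^n$, then $\divg Z=|X|^{-n}T_{n-2}(X,X)\geq0$ by
\eqref{eqDivHyp}, and the claim follows from the divergence theorem.

If $n=3$, then \eqref{eqDiv3} and $\divg G=0$ show that $Z+GX/|X|$ is
divergence free. The added field is bounded near $z_0$ and equals $GX/s$
on $\partial D_s$. Therefore
\[
F(s)=\omega_2-\frac1s\int_{D_s}\divg(GX)\,d\mu^b
=\omega_2-\frac1s\int_{D_s}\<G,A\>\,d\mu^b\geq\omega_2 .
\]

This proves the claim. By the coarea formula the left-hand side of
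\eqref{eqConvex} equals $\int_0^{s_1}\rho(s)s^{n-1}F(s)\,ds$, and
\eqref{eqConvex} follows.
\end{proof}

\begin{lemma}\label{lmBound}
For every closed ball $D$ there is a constant $C$ such that
\[
\int_D\sigma_{n-1}(\hess\psi)\,d\mu^b\leq C
\]
for all convex $\psi\in C^{1,1}_{\rm loc}(N)$ with $|\nabla\psi|\leq1$.
\end{lemma}

\begin{proof}
By approximation we may assume that, on a larger ball, $\psi$ is smooth
and convex with $|X|\leq2$. For a cut-off function $\chi$ supported there
and $1\leq j\leq n-1$,
\[
j\int\chi\,\sigma_j
=-\int T_{j-1}(X,\nabla\chi)-\int\chi\,\<\divg T_{j-1},X\>.
\]
By Lemma~\ref{lmDiv} the right-hand side is at most
$C\int_{\operatorname{supp}\chi}(\sigma_{j-1}+\sigma_{j-2})$, where
$\sigma_0=1$ and $\sigma_{-1}=0$. The lemma follows by induction on $j$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Sharp Sobolev inequalities}\label{secHS}
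%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{The convex envelope}

In Euclidean space the next proposition follows from the area formula,
since $\xi$ maps $\cA$ onto a ball. In $N$ there is no such map, but the
conclusion remains true.

\begin{proposition}\label{propCover}
Let $u\in C^2(\Sigma)$ and $L>0$, and assume that $du(\eta)\geq L$ on
$\partial\Sigma$. Set
\[
\cA=\{(x,y)\in T^\perp\Sigma:\ |\xi(x,y)|<L,\ Q(x,y)\geq0\}.
\]
Then for every Borel function $\rho\geq0$ on $[0,L)$,
\begin{equation}\label{eqCover}
\int_{\{\zeta\in\bR^n:\,|\zeta|<L\}}\rho(|\zeta|)\,d\zeta
\leq\int_{\cA}\rho(|\xi|)\det Q\,dy\,d\mu(x).
\end{equation}
\end{proposition}

\begin{proof}
Dividing $u$ by $L$, we may take $L=1$. Inequality \eqref{eqCover}
compares two finite measures on $[0,1)$, and the left one has no atom at
$0$. So we may assume that $\rho$ is continuous with compact support in
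$(0,s_1)$, for some $s_1<1$.

\smallskip
\noindent\emph{Step 1: the envelope and its regularization.}
Let $\varphi$ be the supremum of all convex $1$-Lipschitz functions on
$N$ which are at most $u$ on $\Sigma$. Then $\varphi$ belongs to this
class, and $\varphi\geq r-C$ for some $C$. We call $p\in N$ a
\emph{contact point} if it is the image of a point $x\in\Sigma$ with
$u(x)=\varphi(p)$. The contact points form a compact set.

For $0<\varepsilon<1$ consider the Moreau envelope
\[
\varphi_\varepsilon(z)=\min_{p\in N}
\Big(\varphi(p)+\frac{d(p,z)^2}{2\varepsilon}\Big).
\]
It is convex, because $d$ is convex on $N\times N$, and it is locally
semiconcave. Hence $\varphi_\varepsilon\in C^{1,1}_{\rm loc}$. If $p$ is
a minimizer for $z$, then
$\nabla\varphi_\varepsilon(z)=-\varepsilon^{-1}\exp_z^{-1}p$, so
$p=p(z)$ is unique and continuous in $z$. Put
$\xi_z=\varepsilon^{-1}\exp_p^{-1}z\in T_pN$. If $g^t$ denotes the
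geodesic flow on $TN$, then
\begin{equation}\label{eqFlow}
\nabla\varphi_\varepsilon(z)=g^\varepsilon(\xi_z).
\end{equation}
The minimality of $p$ and the convexity of $\varphi$ give
\begin{equation}\label{eqSubgrad}
\varphi(\exp_pv)\geq\varphi(p)+\<\xi_z,v\>\qquad\text{for all }v\in T_pN.
\end{equation}
In particular $|\nabla\varphi_\varepsilon(z)|=|\xi_z|\leq1$.

Since $\varphi-\varepsilon/2\leq\varphi_\varepsilon\leq\varphi$,
convexity along rays from the origin gives
$\partial_r\varphi_\varepsilon\geq1-C/r$. Thus there is a ball $D$,
independent of $\varepsilon$, on which Proposition~\ref{propConvex}
applies:
\begin{equation}\label{eqEps}
\int_{\bR^n}\rho(|\zeta|)\,d\zeta
\leq\int_D\rho(|\nabla\varphi_\varepsilon|)
\det\hess\varphi_\varepsilon\,d\mu^b .
\end{equation}
Only those $z\in D$ matter at which $\nabla\varphi_\varepsilon$ is
differentiable and $|\xi_z|<s_1$. Let $E_1$ consist of such points for
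which $p(z)$ is a contact point, and let $E_0$ consist of the others.

\smallskip
\noindent\emph{Step 2: the set $E_0$.}
Let $z\in E_0$ and $p=p(z)$, and let $\lambda\geq0$ be the least
eigenvalue of $\hess\varphi_\varepsilon(z)$. We claim that
$\lambda\leq C\varepsilon$ for small $\varepsilon$, with $C$ independent
of $z$ and $\varepsilon$.

Extend $\xi_z$ to a vector field $Y$ by parallel transport along the
geodesics issuing from $p$, and set $\Psi(q)=\exp_q(\varepsilon Y(q))$.
Then $\Psi(p)=z$ and $d(q,\Psi(q))=\varepsilon|\xi_z|$, so
\[
\varphi\geq\varphi_\varepsilon\circ\Psi-\tfrac12\varepsilon|\xi_z|^2,
\qquad\text{with equality at }p .
\]
Near $p$ the map $\Psi$ differs from the identity by $O(\varepsilon)$ in
$C^2$, uniformly in $z\in D$. Therefore $\varphi_\varepsilon\circ\Psi$
has a second order Taylor expansion at $p$, with gradient of length at
most $s_1+C\varepsilon<1$ and with Hessian at least
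$(\frac12\lambda-C\varepsilon)b$.

Suppose that $\frac12\lambda>C\varepsilon$. Then on a small closed ball
around $p$, free of contact points, there is a smooth convex function
$\chi$ with $|\nabla\chi|<1$, $\chi(p)=\varphi(p)$, and $\chi<\varphi$
away from $p$. Replace $\varphi$ on this ball by
$\max(\varphi,\chi+\delta)$. For small $\delta>0$ nothing changes near
the boundary of the ball, so the new function is convex and
$1$-Lipschitz, and it is still at most $u$ on $\Sigma$. It exceeds
$\varphi$ at $p$. This contradiction proves the claim.

Consequently
$\det\hess\varphi_\varepsilon\leq
C\varepsilon\,\sigma_{n-1}(\hess\varphi_\varepsilon)$ on $E_0$. By
Lemma~\ref{lmBound}, the set $E_0$ contributes $O(\varepsilon)$ to
\eqref{eqEps}.

\smallskip
\noindent\emph{Step 3: the set $E_1$.}
Let $z\in E_1$, and choose $x\in\Sigma$ over $p=p(z)$ with
$u(x)=\varphi(p)$. The function $\psi=\<\xi_z,\exp_p^{-1}(\cdot)\>$ has
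gradient $\xi_z$ and vanishing Hessian at $p$. By \eqref{eqSubgrad} the
function $u-\psi$ attains its minimum over $\Sigma$ at $x$. If $x$ were a
boundary point we would have $1\leq du(\eta)\leq\<\xi_z,\eta\><1$. So $x$
is an interior point, $\xi_z=\xi(x,y)$ for some $y$, and $Q(x,y)\geq0$ by
\eqref{eqHessRestr}. In view of \eqref{eqFlow} we have shown that, as
subsets of $TN$,
\begin{equation}\label{eqIncl}
\nabla\varphi_\varepsilon(E_1)\subset(g^\varepsilon\circ\xi)(\cA).
\end{equation}

Let $\Pi$ be the $n$-form on $TN$ which, at a vector $v$, is $\rho(|v|)$
times the determinant of the vertical parts of its arguments, taken with
respect to the Levi-Civita connection. The pull-back of $\Pi$ by the
section $\nabla\varphi_\varepsilon$ is the integrand in \eqref{eqEps}. By
\eqref{eqDxi}, the vertical part of the differential of
$\xi:T^\perp\Sigma\to TN$ is block triangular, with diagonal blocks $Q$
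and $I$. Hence
\[
|\xi^*\Pi|=\rho(|\xi|)\,|\det Q|\,dy\,d\mu(x).
\]

Both sets in \eqref{eqIncl} are $n$-rectifiable, and their approximate
tangent planes agree almost everywhere on the smaller one. The section
$\nabla\varphi_\varepsilon$ is injective and Lipschitz on $D$, so the
area formula gives
\[
\int_{E_1}\rho(|\nabla\varphi_\varepsilon|)
\det\hess\varphi_\varepsilon\,d\mu^b
\leq\int_{\cA}\big|(g^\varepsilon\circ\xi)^*\Pi\big| .
\]
As $\varepsilon\to0$ we have $g^\varepsilon\circ\xi\to\xi$ in $C^1$ on the
relatively compact set $\cA$. The last integral therefore converges to
the right-hand side of \eqref{eqCover}. Together with \eqref{eqEps} and
Step 2, this completes the proof.
\end{proof}

From here on, the proofs of \eqref{eqSharp} and \eqref{eqLog} follow the
Euclidean arguments of \cite{BrIso,BrLog}. General radial weights are
used in a similar way in \cite{BE}.

\subsection{The Hoffman--Spruck inequality}

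\begin{proof}[Proof of the first part of Theorem~\ref{THM-Main}]
By approximation we may assume that $f>0$. Since $t\mapsto t^{(k-1)/k}$
is subadditive, we may also assume that $\Sigma$ is connected. Put
$M=\int_\Sigma f^{k/(k-1)}\,d\mu$ and define $\lambda$ by
$\cE(f)=k\lambda M$. Then $\lambda>0$, because $N$ contains no closed
minimal submanifold. Apply Lemma~\ref{lmNeumann} with
$h=k\lambda f^{1/(k-1)}$, and take $L=1$. On $\cA$ the inequality of
arithmetic and geometric means gives
\[
\det Q\leq\Big(\frac{\tr Q}{k}\Big)^k\leq\lambda^kf^{\frac{k}{k-1}}.
\]

If $l=1$, choose $\rho(s)=(1-s^2)^{-1/2}$. The integral of
$\rho(|\zeta|)$ over any chord of the unit ball is $\pi$. Thus
\eqref{eqCover} gives $\pi|B^k|\leq\pi\lambda^kM$.

If $l\geq2$, let $\rho$ be the characteristic function of $(s,1)$. For
fixed $x$, the set of $y$ with $s<|\xi(x,y)|<1$ has volume at most
$\frac l2|B^l|(1-s^2)$. Thus \eqref{eqCover} gives
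\[
|B^n|(1-s^n)\leq\tfrac l2|B^l|(1-s^2)\lambda^kM .
\]
Letting $s\to1$ we find $\lambda^kM\geq n|B^n|/(l|B^l|)$. For $l=2$ this
number is $|B^k|$, by \eqref{eqArch}.

In all cases the claim follows from
$\cE(f)=k(\lambda^kM)^{1/k}\|f\|_{k/(k-1)}$.
\end{proof}

\subsection{The logarithmic Sobolev inequality}

\begin{proof}[Proof of the second part of Theorem~\ref{THM-Main}]
Suppose first that $\Sigma$ is connected. Let
\[
\kappa=\int_\Sigma f\big(|\nabla\log f|^2+|H|^2-\log f\big)\,d\mu,
\]
and solve
$\divg(f\nabla u)=f(\kappa+\log f-|\nabla\log f|^2-|H|^2)$. Completing
squares, we find
\[
\tr Q=\kappa+\log f+\tfrac14|\xi|^2
-|\nabla\log f+\tfrac12\nabla u|^2-|H+\tfrac12y|^2 .
\]
Where $Q\geq0$ we have $\det Q\leq e^{\tr Q-k}$, and so
\[
e^{-|\xi|^2/4}\det Q\leq e^{\kappa-k}f\,e^{-|H+y/2|^2}.
\]
As $\partial\Sigma$ is empty, Proposition~\ref{propCover} holds for every
$L$. With $\rho(s)=e^{-s^2/4}$ and $L\to\infty$ it yields
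$(4\pi)^{n/2}\leq e^{\kappa-k}(4\pi)^{l/2}$, which is \eqref{eqLog}.

In general let $t_i\leq1$ be the integrals of $f$ over the components of
$\Sigma$. Apply the connected case to $f/t_i$, multiply by $t_i$ and sum,
using $-t_i\log t_i\geq0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Passing to the sphere at infinity}\label{secInfty}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We turn to \eqref{eqRefined}, so $k\geq3$. Since $\bH^{k+1}$ is totally
geodesic in $\bH^{k+2}$, we may assume that $n=k+2$. We write $d=k+1$ for
the dimension of the sphere at infinity.

A function on $\Sigma$ will determine a conformal metric on this sphere,
much as a horospherically convex hypersurface does in \cite{EGM}. The
Sobolev inequality on the sphere at infinity has been used before, in
\cite{BHW,GWW}, to estimate limits of curvature flows.

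\subsection{Busemann functions}

Let $V_{(0)},\dots,V_{(n)}$ be the coordinate functions of $\bR^{n,1}$,
restricted to the hyperboloid $\bH^n$. For $\theta\in S^d\subset\bR^n$
set
\[
p(x,\theta)=-\log\Big(V_{(0)}(x)-\sum_{i=1}^n\theta^iV_{(i)}(x)\Big).
\]
As a vector in $\bR^{n,1}$, the gradient in $x$ is
$\nabla_xp=e^p(1,\theta)-x$. It has unit length. Since
$\hess V_{(i)}=V_{(i)}b$, we have
\begin{equation}\label{eqBus}
\hess_xp=-b+d_xp\otimes d_xp .
\end{equation}
The vector $(1,\theta)$ is null. Hence, for fixed $x$, the map
$\theta\mapsto\nabla_xp$ is a conformal diffeomorphism from $S^d$ to the
unit sphere of $T_x\bH^n$, which stretches lengths by $e^p$. So $e^{2p}$
times the round metric has scalar curvature $d(d-1)$, that is,
\begin{equation}\label{eqRound}
1-\frac2d\Delta_\theta p-\frac{d-2}d|\nabla_\theta p|^2=e^{2p}.
\end{equation}

For fixed $\theta$, the unit vector field $Y=-\nabla_xp$ has tangential
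divergence at least $k-1$ along $\Sigma$, by \eqref{eqBus}. The first
variation formula then gives the familiar linear inequality
\begin{equation}\label{eqLinear}
(k-1)\|f\|_1\leq-\int_\Sigma\<\nabla f+fH,Y\>\,d\mu
+\int_{\partial\Sigma}f\<Y,\eta\>\,d\mu\leq\cE(f).
\end{equation}

\subsection{A conformally invariant estimate}

Let $u\in C^2(\Sigma)$ satisfy $du(\eta)=1$ on $\partial\Sigma$. The set
\[
\cU=\{(x,y)\in T^\perp\Sigma:\ x\notin\partial\Sigma,\ y\neq0,\
|\xi(x,y)|=1\}
\]
is a $C^1$ circle bundle over the interior points with $|\nabla u|<1$.
Let $d\alpha$ be the angular measure on its fibres. On $\cU$ define
\[
P=I-\nabla u\otimes\nabla u,\qquad W=Q+P .
\]
On $\cU^+=\cU\cap\{W>0\}$ define also
$\Theta=1-\frac2d\tr(PW^{-1})$, and write $\Theta_+=\max(\Theta,0)$.

\begin{proposition}\label{propYamabe}
With this notation,
\begin{equation}\label{eqYamabe}
\omega_d\leq\int_{\cU^+}\Theta_+^{d/2}\det W\,d\alpha\,d\mu(x).
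\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the Gauss map.}
Define the $C^1$ map $\Phi:\cU\to S^d$ by
$\nabla_xp(x,\Phi(x,y))=\xi(x,y)$. Along a curve in $\cU$ put
$\theta=\Phi(x,y)$ and $\zeta=(\partial_\theta\nabla_xp)\dot\theta$. Then
$\zeta\perp\xi$ and $|\zeta|=e^p|\dot\theta|$. Differentiating the
definition of $\Phi$, and using \eqref{eqBus} and \eqref{eqDxi}, we get
\begin{equation}\label{eqZeta}
\zeta=\nabla_t\,\xi+\dot x-\<\xi,\dot x\>\xi,\qquad\zeta^T=W\dot x .
\end{equation}
Let $y'$ be the rotation of $y$ by a right angle in the normal plane.
Rotation of the fibre at unit angular speed gives $\zeta=\pm y'$, of
length $|y|$. The orthogonal complement of $y'$ in $\xi^\perp$ projects
onto $T_x\Sigma$ with Jacobian $|y|$. These two factors cancel. So the
Jacobian of $\Phi$ with respect to $d\alpha\,d\mu$ satisfies
\begin{equation}\label{eqJac}
(e^p)^d\,|\operatorname{Jac}\Phi|=|\det W| .
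\end{equation}

\smallskip
\noindent\emph{Step 2: the support function.}
The function
\[
c(\theta)=\max_{x\in\Sigma}\big(p(x,\theta)-u(x)\big)
\]
is semiconvex on $S^d$, hence twice differentiable almost everywhere.
Let $x$ be a maximizer for $\theta$. If $x\in\partial\Sigma$, then
$\<\nabla_xp,\eta\>\geq1$, so $\nabla_xp=\eta$. If $x$ is an interior
point, then $\nabla_xp=\xi(x,y)$ for some $y$. The directions $\theta$
for which $x\in\partial\Sigma$ or $y=0$ lie in $C^1$ images of manifolds
of dimension less than $d$, and so form a null set. The critical values
of $\Phi$ form a null set as well. At an interior maximizer we have
$W=\hess^\Sigma(u-p)\geq0$, by \eqref{eqHessRestr} and \eqref{eqBus}. We
conclude that for almost every $\theta$ a maximizer gives a point
$(x,y)\in\cU^+$ with $\Phi(x,y)=\theta$.

Fix such a $\theta$ at which $c$ is twice differentiable. A local inverse
of $\Phi$ provides a $C^1$ family $x(\theta')$ of critical points of
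$p(\cdot,\theta')-u$. The function
\[
\tilde c(\theta')=p(x(\theta'),\theta')-u(x(\theta'))
\]
touches $c$ from below at $\theta$. Its gradient is
$\nabla_\theta p(x(\theta'),\theta')$, so $\tilde c$ is of class $C^2$.
By \eqref{eqZeta},
\[
\hess\tilde c\,(\dot\theta,\dot\theta)
=\hess_\theta p\,(\dot\theta,\dot\theta)+\<\zeta,\dot x\>
=\hess_\theta p\,(\dot\theta,\dot\theta)+\<W^{-1}\zeta^T,\zeta^T\>.
\]
As $\dot\theta$ runs through an orthonormal basis, $e^{-p}\zeta$ runs
through an orthonormal basis of $\xi^\perp$. The tensors
$\zeta^T\otimes\zeta^T$ therefore add up to $e^{2p}P$, and
\[
\Delta c\geq\Delta_\theta p+e^{2p}\tr(PW^{-1})\qquad\text{at }\theta .
\]
Together with \eqref{eqRound} this gives, almost everywhere,
\begin{equation}\label{eqScalBound}
\cS:=1-\frac2d\Delta c-\frac{d-2}d|\nabla c|^2\leq e^{2p}\,\Theta .
\end{equation}

\smallskip
\noindent\emph{Step 3: integration.}
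Put $w=e^{(d-2)c/2}$. Since $c$ is semiconvex, its distributional
Laplacian dominates the pointwise one. Hence
$\int w^2\Delta c\leq-(d-2)\int w^2|\nabla c|^2$, and
\[
\int_{S^d}w^2\cS
\geq\int_{S^d}\Big(w^2+\frac{4}{d(d-2)}|\nabla w|^2\Big)
\geq\omega_d^{\frac2d}
\Big(\int_{S^d}w^{\frac{2d}{d-2}}\Big)^{\frac{d-2}d}.
\]
The second inequality is the sharp Sobolev inequality on the round sphere
\cite{Aubin}. H\"older's inequality now gives
$\int_{S^d}\cS_+^{d/2}\geq\omega_d$. Insert \eqref{eqScalBound} and apply
the area formula to $\Phi$. By \eqref{eqJac} the powers of $e^p$ cancel,
and \eqref{eqYamabe} follows.
\end{proof}

\begin{proof}[Proof of the third part of Theorem~\ref{THM-Main}]
We may assume that $f>0$. By subadditivity and the triangle inequality in
$\bR^2$, we may also assume that $\Sigma$ is connected. Since
$\beta_k<k-1$, Inequality \eqref{eqLinear} shows that there is
$\lambda>0$ for which
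\[
h=\big(k^2\lambda^2f^{\frac2{k-1}}+\beta_k^2\big)^{1/2}
\qquad\text{satisfies}\qquad\int_\Sigma fh\,d\mu=\cE(f).
\]
Let $u$ be given by Lemma~\ref{lmNeumann}. On $\cU^+$ we have
$\tr(W-P)=\tr Q\leq h$, so Lemma~\ref{lmMatrix} gives
\[
\Theta_+^{d/2}\det W\leq\lambda^kf^{\frac k{k-1}}.
\]
Put $M=\int_\Sigma f^{k/(k-1)}\,d\mu$. From \eqref{eqYamabe} and
\eqref{eqArch} we get $\lambda^kM\geq|B^k|$. The triangle inequality in
$\bR^2$ finally yields
\[
\cE(f)^2=\Big(\int_\Sigma fh\,d\mu\Big)^2
\geq k^2\lambda^2M^2+\beta_k^2\|f\|_1^2
\geq k^2|B^k|^{\frac2k}\|f\|_{\frac k{k-1}}^2+\beta_k^2\|f\|_1^2.
\qedhere
\]
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Penrose type inequalities}\label{secPenrose}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Closed hypersurfaces}

The area radius $\varrho$ of a closed hypersurface $\Sigma$ in $\bH^n$ is
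defined by $|\Sigma|=\omega_{n-1}\varrho^{n-1}$. Set
\[
a_n=\Big(\frac{|B^{n-1}|}{\omega_{n-1}}\Big)^{\frac1{n-1}},\qquad
b_3=0,\qquad b_n=\frac{(n-2)(n-4)}{n(n-1)}\quad(n\geq4).
\]
Then $a_n=1-O(n^{-1}\log n)$ and $b_n=1-O(n^{-1})$.
Theorem~\ref{THM-Main} with $f=1$ gives the following estimate.

\begin{corollary}\label{corClosed}
Every closed immersed hypersurface in $\bH^n$, $n\geq3$, satisfies
\begin{equation}\label{eqClosed}
\int_\Sigma|H|\,d\mu\geq(n-1)\,\omega_{n-1}\,\varrho^{n-2}
\sqrt{a_n^2+b_n^2\varrho^2}.
\end{equation}
\end{corollary}

For a geodesic sphere the left-hand side equals
$(n-1)\omega_{n-1}\varrho^{n-2}\sqrt{1+\varrho^2}$. So \eqref{eqClosed}
is optimal up to a factor which tends to one as $n\to\infty$, uniformly
in the area.

\subsection{The mass of a graph}

Let $V=\cosh r$, and write $\bH^{n+1}$ as $\bH^n\times\bR$ with the
metric $b+V^2ds^2$. Let $\Omega\subset\bH^n$ be a bounded open set with
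smooth boundary. Let $F:\bH^n\setminus\Omega\to\bR$ be asymptotically
hyperbolic and balanced at infinity in the sense of
\cite[Section 2.2]{DGS}. Assume that $F$ is locally constant on
$\partial\Omega$, that $|dF|\to\infty$ there, and that the graph of $F$
has $\scal\geq-n(n-1)$. According to \cite[Proposition 4.1]{DGS}, the
mass $m$ of the graph then satisfies
\begin{equation}\label{eqMass}
2(n-1)\,\omega_{n-1}\,m\geq\int_{\partial\Omega}VH\,d\mu ,
\end{equation}
where $H$ now denotes the scalar mean curvature of $\partial\Omega$ in
$\bH^n$.

\begin{theorem}\label{THM-Penrose}
In this situation assume that $H\geq0$, and that $\Omega$ contains the
ball of radius $r_0$ about the origin. Let $\varrho$ be the area radius
of $\partial\Omega$. Then
\begin{equation}\label{eqPenrose}
m\geq\frac12V(r_0)\,\varrho^{n-2}\sqrt{a_n^2+b_n^2\varrho^2}.
\end{equation}
\end{theorem}

\begin{proof}
On $\partial\Omega$ we have $VH\geq V(r_0)|H|$. Combine \eqref{eqMass}
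with \eqref{eqClosed}.
\end{proof}

We close with some comments on the scope of these results.

\begin{remark}~
\begin{enumerate}
\item For the anti-de Sitter Schwarzschild graph,
$m=\frac12V(r_0)\varrho^{n-2}\sqrt{1+\varrho^2}$. The coefficient of
$V(r_0)\varrho^{n-2}$ obtained from \eqref{eqHS} in \cite{DGS} is
$\frac{n-2}{2^n(n-1)n^{n/(n-1)}}$. In \eqref{eqPenrose} it is at least
$a_n/2$, which tends to the optimal value $1/2$. Still,
\eqref{eqPenrose} is not the conjectured Penrose inequality, and for
large $\varrho$ the linear bound $m\geq\frac12V(r_0)\varrho^{n-1}$ of
\cite{DGS} is better.
\item By shrinking $\Sigma$ one sees that \eqref{eqClosed} with $a_n=1$
would imply the Minkowski inequality for all closed hypersurfaces of
$\bR^n$. For embedded surfaces in $\bR^3$ that inequality was proved
recently \cite{FM,LL}. For $n\geq4$ it appears to be open even for mean
convex hypersurfaces, and we do not prove it.
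\item The comparison in Corollary~\ref{corMin} is with a Euclidean ball.
One expects that a geodesic ball of the same volume in $\bH^k$ can be
used instead. Inequality \eqref{eqRefined} is a step in this direction,
but does not reach it.
\end{enumerate}
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{A matrix inequality}\label{appMatrix}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The following lemma takes the place of the inequality of arithmetic and
geometric means in Section~\ref{secInfty}.

\begin{lemma}\label{lmMatrix}
Let $k\geq3$ and $d=k+1$. Let $W$ and $P$ be symmetric $k\times k$
matrices with $W>0$, $0\leq P\leq I$ and $\tr P\geq k-1$. Suppose that
$\Theta=1-\frac2d\tr(PW^{-1})$ is positive, and put
$J=\Theta^{d/2}\det W$. Then
\[
\tr(W-P)\geq\big(k^2J^{2/k}+\beta_k^2\big)^{1/2}.
\]
\end{lemma}

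\begin{proof}
Set $\gamma=\tr P$, $t=\tr(PW^{-1})/\gamma$ and $q=2\gamma/d$. Then
\[
1\leq q<2,\qquad\Theta=1-qt,\qquad0<t<1,\qquad\gamma(q-1)\geq\beta_k .
\]
The Cauchy--Schwarz inequality gives $\tr(PW)\geq\gamma/t$. For
$0\leq\tau<1$, Bernoulli's inequality applied to the eigenvalues of $P$
gives $\det(I-\tau P)\geq(1-\tau)^\gamma$. By the inequality of
arithmetic and geometric means,
\[
\tr W=\tr\big((I-\tau P)W\big)+\tau\tr(PW)
\geq k(1-\tau)^{\frac\gamma k}(\det W)^{\frac1k}+\frac{\tau\gamma}t .
\]
Given $a\in(0,1]$, choose $\tau$ so that $1-\tau=a\Theta^{1/q}$. Since
$a^{\gamma/k}\geq a$, we obtain
\begin{equation}\label{eqA1}
\tr(W-P)\geq a\,kJ^{1/k}+\frac\gamma t\big(1-t-a\Theta^{1/q}\big).
\end{equation}
The exponent $(2-q)/q$ lies in $(0,1]$, so Bernoulli's inequality also
gives
\[
\Theta^{2/q}=(1-qt)(1-qt)^{\frac{2-q}q}
\leq(1-qt)\big(1-(2-q)t\big)=(1-t)^2-(q-1)^2t^2 .
\]
Hence $1-t\geq a\Theta^{1/q}+\sqrt{1-a^2}\,(q-1)t$. Inserting this into
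\eqref{eqA1} yields
\[
\tr(W-P)\geq a\,kJ^{1/k}+\sqrt{1-a^2}\,\beta_k ,
\]
and it remains to maximize over $a$.
\end{proof}

\end{document}
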